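# The circular law for weighted regular digraphs, for every weight law of finite variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cook proved the circular law for a uniformly random $d$-regular digraph with i.i.d. edge weights, assuming that $d$ is proportional to $n$ and that the weights have $4+\eta$ moments. We prove it for every $d\to\infty$ and every centered weight law of unit variance. When $d\ge(\log n)^{150}$ the graph need not be random: we prove the law for a large class of deterministic doubly stochastic variance profiles, including all symmetric ones. The weights may be discrete.

## 1. Introduction

Throughout, $\xi$ is a fixed complex random variable with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$, and the $\xi_{ij}$ are independent copies of it. Nothing else is assumed about $\xi$. A sequence of random $n\times n$ matrices *obeys the circular law* if its empirical spectral distribution converges weakly in probability to the uniform law on the unit disc.

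Let $A$ be uniform among the $n\times n$ zero-one matrices with all row and column sums $d$, and independent of the weights. Cook [1] proved that $d^{-1/2}(A_{ij}\xi_{ij})$ obeys the circular law if $d=\lfloor pn\rfloor$ with $p\in(0,1)$ fixed and $\mathbb E|\xi|^{4+\eta}<\infty$.

### Previous results

For unweighted random regular digraphs, the circular law is due to Cook [2] for at least polylogarithmic degree, and to Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef [3] for slowly growing degree. Cook remarks in [2] that his method also applies to sparse weighted graphs. He and Huang [4] proved the oriented Kesten–McKay law for fixed degree. Independent Bernoulli masks are treated in [5, 6].

The strongest result for weighted graphs is that of Han and Song [7]. They prove the circular law for $(\sqrt{s_{ij}}\,\xi_{ij})$ whenever $(s_{ij})$ is doubly stochastic and $\max s_{ij}\to0$, provided that
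$$\int_0^1\sup_w\mathbb P(|\xi-w|\le t)\,\frac{dt}t<\infty. \tag{1.1}$$
This excludes every law with an atom, such as random signs. They also show that their conclusion can fail for an atomic law, even when $\max s_{ij}<n^{-\alpha}$ with $0<\alpha<1/3$.

For atomic laws and deterministic profiles, the results we know concern dense profiles [8] or one-dimensional bands [9, 10]. Han [10] reaches bandwidth $\gg\log n$ for periodic block-tridiagonal matrices with real subgaussian entries. For scalar bands, polynomial bandwidth was required; see [7, §1].

### New results

**Theorem A.** *If $d=d(n)\le n$ tends to infinity, then $d^{-1/2}(A_{ij}\xi_{ij})$ obeys the circular law.*

The degree condition is optimal. If $d$ is bounded and $\mathbb P(\xi=0)>0$, a positive fraction of the rows vanish.

A *circulation* is a nonnegative matrix whose $i$th row sum equals its $i$th column sum for every $i$. Its *mass* is the sum of its entries. For $B\subset[n]^2$, write $s(B)=\sum_{(i,j)\in B}s_{ij}$.

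**Theorem B.** *Let $S=(s_{ij})$ be deterministic and doubly stochastic, with $\max s_{ij}\le1/d$ and $d\ge(\log n)^{150}$. Assume:*

**(R)** *For every $B$ with $s(B)\le nd^{-1/50}$, there is a circulation $P\le S$ that vanishes on $B$ and has mass $n-o(n)$, uniformly in $B$.*

*Then $(\sqrt{s_{ij}}\,\xi_{ij})$ obeys the circular law. Condition (R) holds in each of the following cases:*

1. *$S$ is symmetric.*
2. *$S$ is a nonnegative combination of directed cycles of length $o(d^{1/50})$.*
3. *$\|S-n^{-1}\mathbf 1\mathbf 1^{\mathsf T}\|\to0$.*
4. *$d\ge n^{0.99}$.*

Case 1 covers every undirected regular graph of degree at least $(\log n)^{150}$, connected or not, with independent weights on the two orientations of each edge. In particular, it covers periodic band matrices in every dimension. The profiles in Theorem B give the circular law for *every* entry law, which is the property asked about in Tikhomirov's Problem 8 [11].

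The new content of both theorems is for laws that violate (1.1). By the counterexample in [7], (R) cannot simply be deleted. We have not optimized the exponents. We do not prove Theorem B for arbitrarily slow growth of $d$, and we do not claim almost sure convergence.

### Method

From Han and Song we take the idea of comparing the determinant with its second moment, which is a permanent, and of bounding that permanent by Gurvits' inequality. Their comparison relies on (1.1).

Our replacement is Proposition 5. It shows that, outside a small set of rows and columns, the inverse matrix is bounded after a diagonal rescaling. This lets us replace the log-determinant by a rescaled regularization, which concentrates strongly enough for a union bound over all rescalings. The proof of Theorem B uses no least singular value estimate.

For slowly growing $d$ in Theorem A, we add an expansion argument in the spirit of [3, 5, 6].

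## 2. Preliminaries

In Sections 2 and 3, $S$ is any doubly stochastic matrix with entries at most $1/d$, where $d\to\infty$. Necessarily $d\le n$. Put
$$\sigma_{ij}=\sqrt{s_{ij}},\qquad X=(\sigma_{ij}\xi_{ij}),\qquad u_n(w)=\tfrac1n\log|\det(X-w)|.$$
Let $U(w)=(|w|^2-1)/2$ for $|w|\le1$, and $U(w)=\log|w|$ otherwise.

We write $M_i$ for the $i$th row of $M$ and $M_{I,J}$ for a submatrix. Constants $c,C>0$ may depend on the law of $\xi$ and on fixed spectral parameters. We take $n$ large, and "w.h.p." means with probability $1-o(1)$.

We use the following known results.

**(T1) Kleitman [12].** Given $m$ vectors of norm at least $1$ in a normed space, at most $\binom m{\lfloor m/2\rfloor}$ of their $2^m$ subset sums lie in any set of diameter less than $1$.

**(T2) Talagrand [13].** If $F$ is a convex $\Lambda$-Lipschitz function of independent complex variables bounded by $K$, then $\mathbb Ee^{t(F-\mathbb EF)}\le e^{Ct^2K^2\Lambda^2}$ for all real $t$. By Cauchy–Schwarz, the same holds for a difference of two such functions.

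**(T3) Geometric Brascamp–Lieb inequality [14].** Suppose orthogonal projections $P_j$ of a Euclidean space and numbers $p_j>0$ satisfy $\sum p_jP_j=\mathrm{Id}$. For a standard Gaussian vector $\zeta$ and functions $F_j\ge0$,
$$\mathbb E\prod_j F_j(P_j\zeta)^{p_j}\le\prod_j\big(\mathbb EF_j(P_j\zeta)\big)^{p_j}.$$

**(T4) Schrijver–Gurvits [15].** If $H$ is nonnegative and $Q$ is doubly stochastic with support inside that of $H$, then
$$\log\operatorname{per}H\ge\sum_{i,j}\Big[Q_{ij}\log\frac{H_{ij}}{Q_{ij}}+(1-Q_{ij})\log(1-Q_{ij})\Big].$$

**(T5) Spectral gap.** For $A$ as in Theorem A, w.h.p. $\|A-\frac dn\mathbf 1\mathbf 1^{\mathsf T}\|\le C\sqrt d$. See [16] for $d\le n^{2/3}$ and [17] for $n^{2/3}\le d\le n/2$. Larger $d$ follows by taking complements.

Let $\xi'$ be an independent copy of $\xi$, and put $p_0=\mathbb P(|\xi-\xi'|\ge1)$. Since $\mathbb E|\xi-\xi'|^2=2$, we have $p_0>0$.

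**Lemma 1.** *Let $y,v_1,\dots,v_n$ lie in a complex normed space, with $\|v_h\|\ge\beta>0$ for at least $m$ indices. For independent copies $\xi_h$ of $\xi$,*
$$\mathbb P\Big(\Big\|y+\sum_h\xi_hv_h\Big\|\le\beta/3\Big)\le Cm^{-1/2}.$$

*Proof.* Generate each $\xi_h$ by a fair choice between two independent copies, and condition on the copies. Among the $m$ given indices, the copies differ by at least $1$ for $m'\sim\mathrm{Bin}(m,p_0)$ indices. By (T1), the conditional probability is at most $C(1+m')^{-1/2}$. Now take expectations. ∎

**Lemma 2.** *For fixed $w$ and $\eta>0$, the quantity*
$$\tfrac1{2n}\log\det\big((X-w)^*(X-w)+\eta^2\big)$$
*converges in $L^1$, uniformly in $S$, to a number $U_\eta(w)$. Moreover $U_\eta(w)\downarrow U(w)$ as $\eta\downarrow0$.*

*Proof.* The quantity is the average of a Lipschitz function over the singular values. Changing one entry by $t$ changes it by $O(|t|/n)$, so its variance is $O(1/n)$ by Efron–Stein. By Hoffman–Wielandt, it suffices to find the limit of the mean when $\xi$ is bounded.

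Expand the expected normalized trace of a word of length $p$ in $X,X^*$ as a sum over closed walks. In a nonzero term, every entry used occurs at least twice. Fix a walk shape with $v$ vertices and choose a spanning tree. Summing labels from the leaves, using double stochasticity, bounds its contribution by $Cd^{-(p-2v+2)/2}$.

Only $p=2v-2$ survives. Such a walk traverses each edge of a tree once in each direction, and its shape contributes $1-O(1/d)$. The limiting moments therefore agree with those of a Ginibre matrix. Hence the mean singular value law of $X-w$ converges to the Ginibre limit $\nu_w$. This measure is compactly supported and satisfies $\int\log t\,d\nu_w(t)=U(w)$; see [1, Proposition 2.2 and §3]. ∎

**Lemma 3.** *Suppose that for each $r\in(0,1)$ there are integers $k=k_n\ge1$ with the following property. If $w_0$ is uniform on $|w|=r$ and independent of $X$, and $w_l=w_0e^{2\pi\mathrm il/k}$, then w.h.p.*
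$$\frac1k\sum_{l=1}^ku_n(w_l)\ge U(r)-o(1). \tag{2.1}$$
*Then $X$ obeys the circular law. Here $S$ may be random, provided it is independent of the weights.*

*Proof.* Lemma 2 gives $\mathbb E(u_n(w)-U(w))_+\to0$, and these expectations are locally uniformly bounded in $w$.

Let $\bar u_n(r)$ be the mean of $u_n$ on $|w|=r$. Jensen's formula gives $\bar u_n(r)\ge\log r$, which equals $U(r)$ for $r\ge1$.

For $r<1$, the negative part of $\log|w-\lambda|$ is bounded in $L^2$ of the circle, uniformly in $\lambda$. So the negative part of the left side of (2.1) is uniformly integrable, and $\liminf\mathbb E\bar u_n(r)\ge U(r)$.

Using $|x|=2x_+-x$ and Fatou's lemma in $r$, we get $\mathbb E\int_{|w|\le R}|u_n-U|\to0$ for every $R$. The empirical spectral distribution is $\Delta u_n/2\pi$, and the circular law is $\Delta U/2\pi$. ∎

## 3. Scaled determinants

A *scaling* is a pair $\omega=(a,b)$ of positive vectors in $\mathbb R^n$. With $D_a,D_b$ the corresponding diagonal matrices, put
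$$M^\omega=D_a^{-1}MD_b^{-1},\qquad \sigma^\omega_{ij}=\frac{\sigma_{ij}}{a_ib_j},\qquad \varphi(N)=\tfrac12\log\det(1+N^*N),$$
$$\Phi_\omega(M)=\sum_i\log a_i+\sum_j\log b_j+\varphi(M^\omega).$$

The function $\frac12\log(1+t^2)$ is a difference of two even convex $1$-Lipschitz functions, obtained by splitting its second derivative into positive and negative parts. Hence, as in [18], $\varphi$ is a difference of two convex functions that are $\sqrt n$-Lipschitz in Hilbert–Schmidt norm.

For invertible $M$,
$$\Phi_\omega(M)=\log|\det M|+\varphi(D_bM^{-1}D_a). \tag{3.1}$$
For every $M$, Cauchy–Binet gives
$$e^{2\Phi_\omega(M)}=\sum_{|I|=|J|}|\det M_{I^c,J^c}|^2\prod_{i\in I}a_i^2\prod_{j\in J}b_j^2\ \ge\ |\det M|^2. \tag{3.2}$$
Let $\pi$ be the probability measure on pairs $(I,J)$ proportional to these terms. Its marginals are
$$f_i=\pi(i\in I),\qquad g_j=\pi(j\in J).$$
They satisfy
$$\pi(i\in I,\ j\in J)\ge f_ig_j. \tag{3.3}$$
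Indeed, $\pi$ chooses $n$ columns of $[\mathrm{Id}\ \ M^\omega]$ with probability proportional to their squared determinant: those indexed by $I$ in the first block and by $J^c$ in the second. This is a determinantal measure with Hermitian kernel, so the choices of two distinct columns are negatively correlated.

**Lemma 4.** *Fix $w$ and a finite set $\Omega$ of scalings, and let $M=X-w$. With probability at least $1-e^{-n}$, every $\omega\in\Omega$ satisfies*
$$\sum_{i,j}\min\{(\sigma_{ij}^\omega)^2,1\}\,f_ig_j\le C(n+\log|\Omega|).$$

*Proof.* Let $\Pi$ be a fixed orthogonal projection. Let $y$ be a row vector with entries $\tau_j\xi_j+c_j$, where $\tau_j\ge0$ and $c_j$ are deterministic. We first show that
$$\mathbb Ee^{-\|y\Pi\|^2}\le\exp\Big(-c\sum_j\min(\tau_j^2,1)\,\Pi_{jj}\Big). \tag{3.4}$$

Put $\chi(u)=\mathbb Ee^{2\mathrm i\operatorname{Re}(u\xi)}$ and $p_j=\Pi_{jj}$, and omit indices with $p_j=0$. Let $\zeta$ be a standard complex Gaussian vector in the range of $\Pi$, so that $e^{-\|y\Pi\|^2}=\mathbb E_\zeta e^{2\mathrm i\operatorname{Re}(y\zeta)}$. The projections $P_j$ onto $\mathbb C\,\Pi e_j$ satisfy $\sum p_jP_j=\Pi$. By (T3),
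$$\mathbb Ee^{-\|y\Pi\|^2}\le\mathbb E\prod_j|\chi(\tau_j\zeta_j)|\le\prod_j\Big(\mathbb E|\chi(\tau_j\sqrt{p_j}\,Z)|^{1/p_j}\Big)^{p_j},$$
where $Z$ is a standard complex Gaussian scalar.

For $t>0$, the variable $Y=1-|\chi(tZ)|^2$ satisfies
$$\mathbb EY=1-\mathbb Ee^{-t^2|\xi-\xi'|^2}\ge c\min(t^2,1),\qquad 0\le Y\le\min(4t^2|Z|^2,1).$$
By Paley–Zygmund, $Y\ge c\min(t^2,1)$ with probability at least $c$. Take $t=\tau_j\sqrt{p_j}$ and use $|\chi(tZ)|^{1/p_j}\le e^{-Y/(2p_j)}$. The $j$th expectation in the product is then at most $1-c\min(\tau_j^2,1)$. This proves (3.4).

Now put $N=M^\omega$. For $I\subset[n]$, let $\Pi_I$ project onto the kernel of $N_{I^c,[n]}$, and set
$$V_I=\sum_{i\in I}\sum_j\min\{(\sigma^\omega_{ij})^2,1\}(\Pi_I)_{jj},\qquad E_I=\sum_{i\in I}\|N_i\Pi_I\|^2.$$
Conditioning on the rows outside $I$, (3.4) gives $\mathbb Ee^{cV_I-E_I}\le1$. So, with probability at least $1-e^{-n}$,
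$$cV_I\le E_I+2n+\log|\Omega|\qquad\text{for all }I\text{ and }\omega. \tag{3.5}$$

We average (3.5) over $\pi$. The probability of $I$ is proportional to the Gram determinant $Z_I$ of the rows of $N$ outside $I$. For $i\in I$ we have $Z_{I\setminus\{i\}}=Z_I\|N_i\Pi_I\|^2$, and therefore $\mathbb E_\pi E_I\le n$.

If $Z_I>0$, deleting column $j$ multiplies $Z_I$ by $(\Pi_I)_{jj}$. Thus $\pi(j\in J\mid I)=(\Pi_I)_{jj}$. By (3.3), $\mathbb E_\pi V_I$ is at least the sum in the lemma. ∎

## 4. The inverse is bounded after rescaling

In Sections 4 and 5, assume $d\ge(\log n)^{150}$ and put
$$L=\log n,\qquad\delta=d^{-1/50}\le L^{-3},\qquad\kappa=\delta^3,\qquad\varepsilon=\delta^7.$$
For $H\subset[n]$, write $s_i(H)=\sum_{h\in H}s_{ih}$.

Fix $w$ and let $M=X-w$. If $M$ is invertible, define
$$G=M^{-1},\qquad\gamma_j=\|G_j\|,\qquad\beta_i=\max\{t:s_i\{h:\gamma_h\ge t\}\ge4\kappa\},\qquad W_{ji}=\frac{G_{ji}\beta_i}{\gamma_j}.$$

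**Proposition 5.** *Outside an event of probability $O(\delta^5)$, uniformly in $w$, the following holds. If $M$ is invertible, there are sets $\mathcal R,\mathcal C\subset[n]$, each missing at most $2\kappa n$ indices, such that $|W_{ji}|\le e^{CL^2}$ for all $j\in\mathcal C$ and $i\in\mathcal R$.*

*Proof.* For a nonnegative vector $x$, let $Q_i(x)$ be the largest $t$ with $s_i\{h:x_h\ge t\}\ge\kappa$. Indices with $s_{ih}<n^{-2}$ have total weight at most $1/n$. Hence at least $\kappa d/2$ indices satisfy $\sigma_{ih}x_h\ge Q_i(x)/n$. By Lemma 1, for fixed vectors $y,v_h$,
$$\mathbb P\Big(\Big\|y+\sum_hX_{ih}v_h\Big\|<\frac{Q_i((\|v_h\|)_h)}{3n}\Big)\le C(\kappa d)^{-1/2}\le\delta^{23}. \tag{4.1}$$

**Step 1: exceptional events.** Call row $i$ *bad* if $M$ is invertible and $Q_i((|G_{hi}|)_h)>3n$. The numbers $G_{hi}\det M$ are the cofactors of row $i$, so they do not depend on that row. Applying (4.1) to the expansion of $\det M$ along row $i$ shows that it is bad with probability at most $\delta^{23}$. We exclude the event that more than $\kappa n$ rows are bad, which has probability at most $\delta^{20}$.

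Suppose $|I|=|J|$ and $M_{I^c,J^c}$ is invertible. Let $G^{IJ}$ be its inverse, placed in positions $J^c\times I^c$ and extended by zero. Call $(I,J)$ *resonant* if
$$\|M_iG^{IJ}-e_i^{\mathsf T}\|<\frac{Q_i((\|G^{IJ}_h\|)_h)}{3n}\qquad\text{for every }i\in I.$$
The matrix $G^{IJ}$ depends only on rows outside $I$. By (4.1) and the independence of the rows, a given pair is resonant with probability at most $\delta^{23|I|}$.

For integers $0\le\ell\le\log_2n$, define the deterministic numbers
$$\Delta_\ell=n2^{-\ell},\qquad m_\ell=\max\Big\{1,\Big\lfloor\frac{\kappa\varepsilon n}{16\Delta_\ell}\Big\rfloor\Big\}.$$
We also exclude the event that, for some $\ell$, the number of resonant pairs of size $m=m_\ell$ is at least
$$(\varepsilon n\Delta_\ell/4)^m/m!. \tag{4.2}$$
Since $\binom nm^2\le(n^m/m!)(en/m)^m$, Markov's inequality bounds the probability for one $\ell$ by
$$\Big(\frac{4en\delta^{23}}{\varepsilon\Delta_\ell m}\Big)^m\le\Big(\frac{128e\,\delta^{23}}{\kappa\varepsilon^2}\Big)^m\le C\delta^6.$$
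The total excluded probability is $O(\delta^5)$. The rest of the proof is deterministic.

**Step 2: pruning.** Put $\tau_\ell=(20n)^{\ell+1}$ and $\Gamma_\ell=\{(j,i):|W_{ji}|>\tau_\ell\}$. We construct decreasing sets $\mathcal C_\ell,\mathcal R_\ell$ such that:

- (a) the bipartite graph $\Gamma_\ell\cap(\mathcal C_\ell\times\mathcal R_\ell)$ has maximum degree at most $n2^{-\ell}$;
- (b) no $i\in\mathcal R_\ell$ is bad, and each satisfies $s_i(\mathcal C_\ell^c)\le\kappa$.

Start with all columns and all rows that are not bad. Given stage $\ell\le\log_2n$, we show in Steps 3 and 4 that
$$E:=\Gamma_{\ell+1}\cap(\mathcal C_\ell\times\mathcal R_\ell)\quad\text{satisfies}\quad|E|<\varepsilon n\Delta_\ell. \tag{4.3}$$
Granting this, delete the vertices of $E$-degree greater than $\Delta_\ell/2$. There are at most $2\varepsilon n$ on each side. Then delete the rows that violate (b). This gives stage $\ell+1$.

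After $\lfloor\log_2n\rfloor+1$ stages, the graph in (a) is empty. Call the final sets $\mathcal C,\mathcal R$. We have $|\mathcal C^c|\le C\varepsilon Ln$. Every row deleted because of (b) has $s_i(\mathcal C^c)>\kappa$. By double stochasticity, there are at most $C\varepsilon Ln/\kappa=o(\kappa n)$ such rows. So (4.3) implies the proposition.

**Step 3: many isolated matchings.** Suppose (4.3) fails, and write $\Delta=\Delta_\ell$ and $m=m_\ell$. In a list of edges $(j_u,i_u)$ of $E$, call the index $u$ *clean* if the set
$$K_u=\{h\in\mathcal C_\ell:(h,i_v)\in\Gamma_\ell\text{ for some }v\ne u\}$$
satisfies $j_u\notin K_u$ and $s_{i_u}(K_u)\le\kappa$. Call the list clean if all its indices are clean.

We claim that a list of $m$ independent uniform edges is clean with probability at least $4^{-m}$. This is trivial if $m=1$. Otherwise, sample $2m$ edges. For fixed $h\in\mathcal C_\ell$, property (a) gives
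$$\mathbb P\big((h,i_v)\in\Gamma_\ell\big)\le\Delta^2/|E|\le\Delta/(\varepsilon n).$$
The set $K_u$ is independent of the $u$th edge. So $u$ fails to be clean with probability at most
$$\frac{2m\Delta}{\varepsilon n}(1+\kappa^{-1})\le\frac14.$$
With probability at least $1/2$, some $m$ indices are therefore clean, and they form a clean sublist. The claim follows from $2\binom{2m}m\le4^m$.

In a clean list the $i_u$ are distinct, as are the $j_u$. For $I=\{i_u\}$ and $J=\{j_u\}$, the graph $\Gamma_\ell\cap(J\times I)$ is exactly the listed matching. Thus each pair $(I,J)$ arises from at most $m!$ clean lists, and the number of pairs that arise is at least (4.2). It remains to show that they are all resonant, which contradicts Step 1.

**Step 4: clean lists give resonant pairs.** The matched entries of $W_{J,I}$ exceed $\tau_{\ell+1}=20n\tau_\ell$ in modulus, and its other entries are at most $\tau_\ell$ in modulus. Hence $W_{J,I}$ and $G_{J,I}$ are invertible.

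Let $Y=(G_{J,I})^{-1}G_{J,[n]}$, with rows $Y_i$ indexed by $I$. Then
$$\sum_{i\in I}W_{ji}\,\frac{Y_i}{\beta_i}=\frac{G_j}{\gamma_j}\qquad(j\in J).$$
The right side is a unit vector. Taking $j$ matched to the index that maximizes $\|Y_i\|/\beta_i$ gives
$$\|Y_i\|\le2\beta_i/\tau_{\ell+1}\qquad(i\in I). \tag{4.4}$$

The matrix $G'=G-G_{[n],I}Y$ vanishes on the rows $J$ and on the columns $I$. Moreover $M_iG'=e_i^{\mathsf T}$ for $i\notin I$, and $M_iG'=e_i^{\mathsf T}-Y_i$ for $i\in I$. Thus $M_{I^c,J^c}$ is invertible and $G'=G^{IJ}$.

Fix $i=i_u$. Consider the indices $h\in\mathcal C_\ell\setminus K_u$ with $\gamma_h\ge\beta_i$ and $|G_{hi}|\le3n$. By (b) and cleanness, their $s_i$-weight is at least $4\kappa-3\kappa=\kappa$. Each such $h$ has $|W_{hi'}|\le\tau_\ell$ for every $i'\in I$, including $i'=i$. By (4.4),
$$\|G'_h-G_h\|\le2n\gamma_h\tau_\ell/\tau_{\ell+1}=\gamma_h/10.$$
Therefore $Q_i((\|G'_h\|)_h)\ge0.9\beta_i$. On the other hand,
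$$\|M_iG'-e_i^{\mathsf T}\|=\|Y_i\|\le\frac{\beta_i}{200n^2}.$$
So $(I,J)$ is resonant. ∎

## 5. Proof of Theorem B

Fix $r\in(0,1)$. Put $k=\lfloor1/\delta\rfloor$ and $\rho=\exp(-L^{5/2})$, and take $w_0,\dots,w_k$ as in Lemma 3.

Let $\Omega$ consist of the scalings for which all $\log a_i$ and $\log b_j$ are integers in $[-n^3,n^3]$. Then $\log|\Omega|\le CnL$. Put
$$B(\omega)=\{(i,j):\sigma_{ij}^\omega>\delta^4\},$$
and call $\omega\in\Omega$ *admissible* if $s(B(\omega))\le\delta^2n/2$.

**Proposition 6.** *W.h.p. there are admissible $\omega_1,\dots,\omega_k$ such that*
$$\Phi_{\omega_l}(X-w)\le\log|\det(X-w_l)|+Cn/L\qquad\text{whenever }|w-w_l|\le\rho.$$

*Proof.* The polynomial $\det(X-w)$ and the cofactors of $X-w$ that are not identically zero have at most $2n^3$ zeros in total. Since $w_0$ is uniform and $k\le n$, w.h.p. every $w_l$ is at distance at least $n^{-6}$ from these zeros. Also, w.h.p. $\|X\|\le n-1$, and the conclusions of Lemma 4 and Proposition 5 hold at every $w_l$.

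Assume all this, fix $l$, and put $M=X-w_l$. Then $|\det M|\ge n^{-6n}$, so $\|G\|\le n^{7n}$. All $\gamma_j$ and $\beta_i$ lie in $[n^{-1},n^{7n}]$.

**An initial scaling.** Let $\tau=e^{CL^2}$ be the bound in Proposition 5. For $i\in\mathcal R$ and $j\in\mathcal C$, let $a_i^0$ and $b_j^0$ be $\beta_i/(n\tau)$ and $1/\gamma_j$, rounded down to integer powers of $e$. Set all other coordinates equal to $e^{-n^3}$. Every entry of $D_{b^0}GD_{a^0}$ then has modulus at most $1/n$. By (3.1),
$$\Phi_{\omega^0}(M)\le\log|\det M|+1.$$

Let $B^0$ consist of the pairs $(i,j)$ with $i\notin\mathcal R$, or $j\notin\mathcal C$, or $\gamma_j>\beta_i$. Then $s(B^0)\le8\kappa n$. Outside $B^0$ we have $\sigma_{ij}^{\omega^0}\le e^2n\tau\le\delta^4e^T$ for an integer $T=O(L^2)$.

**Improving the scaling.** Among scalings with all $\log(a_i/a_i^0)$ and $\log(b_j/b_j^0)$ in $\{0,\dots,T\}$, choose $\omega$ to minimize
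$$\Phi_\omega(M)+\delta\sum_{(i,j)\notin B^0}s_{ij}\big\lceil\log_+(\sigma_{ij}^\omega/\delta^4)\big\rceil.$$
Then $\omega\in\Omega$, and comparison with $\omega^0$ gives
$$\Phi_\omega(M)\le\log|\det M|+1+\delta Tn\le\log|\det M|+Cn/L. \tag{5.1}$$

Let $t_{ij}=s_{ij}$ on $B(\omega)\setminus B^0$, and $t_{ij}=0$ elsewhere. Write $t_{i\cdot}$, $t_{\cdot j}$ and $t$ for the row sums, column sums and total.

If $t_{i\cdot}>0$, then $a_i<e^Ta_i^0$, so we may multiply $a_i$ by $e$. This lowers the penalty by $\delta t_{i\cdot}$. By (3.2), it raises $\Phi_\omega$ by $\frac12\log(1+(e^2-1)f_i)\le4f_i$. Minimality gives $f_i\ge\delta t_{i\cdot}/4$. In the same way, $g_j\ge\delta t_{\cdot j}/4$.

Rows and columns with sum less than $t/(4n)$ carry at most half of the total. Hence $\sum t_{ij}t_{i\cdot}t_{\cdot j}\ge t^3/(32n^2)$. Also $\min\{(\sigma^\omega_{ij})^2,1\}\ge\delta^8d\,t_{ij}$. Lemma 4 now gives
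$$\delta^{10}d\,t^3/n^2\le CnL.$$
Since $d=\delta^{-50}$, we get $t\le\delta^{13}n$. Thus $s(B(\omega))\le8\delta^3n+\delta^{13}n$, and $\omega$ is admissible.

**Moving $w$.** Suppose a polynomial of degree at most $n$ has no zero at distance less than $n^{-6}$ from $w_l$. On $|w-w_l|\le\rho$ it changes by a factor $1+O(n^7\rho)$. The same therefore holds for $\det(X-w)$ and for each entry of $(X-w)^{-1}$.

Since $\|D_bGD_a\|_{\rm HS}\le e^{2T}$ and $e^{2T}n^7\rho\to0$, formula (3.1) shows that $\Phi_\omega$ changes by $O(\sqrt n)$. Together with (5.1), this proves the proposition. ∎

Let $\langle\cdot\rangle$ denote the average over a uniform $l\in[k]$ and a uniform $\zeta$ on the unit circle, with
$$w=w_l(1+\rho\zeta)^{1/k}.$$
Then $|w-w_l|\le\rho$. For every $\lambda\in\mathbb C$, Jensen's formula gives
$$\langle\log|\lambda-w|\rangle=\frac1k\,\mathbb E_\zeta\log|\lambda^k-w_0^k-\rho w_0^k\zeta|\ge\log r+\frac{\log\rho}k=\log r-o(1). \tag{5.2}$$

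**Proposition 7.** *Assume (R). W.h.p. every $k$-tuple of admissible scalings satisfies*
$$\langle\Phi_{\omega_l}(X-w)\rangle\ge nU(r)-o(n),$$
*with an error term independent of the tuple.*

*Proof.* Let $B_*=\{(i,j):|\xi_{ij}|>1/\delta\}$. Since $\mathbb Es(B_*)\le\delta^2n$, w.h.p. $s(B_*)\le\delta n/2$. Condition on such a set $B_*$ and on $w_0$.

Fix an admissible tuple, and put $B=B_*\cup\bigcup_lB(\omega_l)$. Then $s(B)\le\delta n$. Condition also on the entries in $B$, and write $\mathbb E'$ for the remaining expectation. The remaining weights are independent, bounded by $1/\delta$, and have a common variance $v=1+o(1)$.

**Concentration.** Outside $B$, all $\sigma_{ij}^{\omega_l}$ are at most $\delta^4$. So $F=\Phi_{\omega_l}(X-w)$ is a difference of two convex $\delta^4\sqrt n$-Lipschitz functions of the remaining weights. By (T2),
$$\mathbb E'e^{t(F-\mathbb E'F)}\le e^{Ct^2\delta^6n}.$$
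Taking $t=2$ and using (3.2), we obtain
$$\mathbb E'F\ge\tfrac12\log\mathbb E'|\det(X-w)|^2-C\delta^6n.$$
By Jensen's inequality, $\langle F\rangle$ obeys the same exponential moment bound. Hence, except with probability $\exp(-cn\delta^{-4})$,
$$\langle F\rangle\ge\tfrac12\big\langle\log\mathbb E'|\det(X-w)|^2\big\rangle-2\delta n. \tag{5.3}$$
There are at most $\exp(CnL/\delta)$ tuples. So w.h.p. (5.3) holds for all of them.

**The second moment.** Write $X=D+Y$ with $D=\mathbb E'X$. The entries of $Y$ are independent and centered, with variances $V_{ij}=v\,s_{ij}\mathbf 1_{(i,j)\notin B}$.

Expand $\det(D-w+Y)$ in monomials in the entries of $Y$. Distinct monomials are orthogonal. Keeping those whose row set equals their column set gives
$$\mathbb E'|\det(X-w)|^2\ge\sum_{J\subset[n]}\operatorname{per}(V_{J,J})\,|\det(D_{J^c,J^c}-w)|^2.$$
Neither $D$ nor $V$ depends on $(l,\zeta)$. Apply (5.2) to each eigenvalue of $D_{J^c,J^c}$, and use the convexity of $(x_J)\mapsto\log\sum e^{x_J}$. This gives
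$$\begin{aligned}\big\langle\log\mathbb E'|\det(X-w)|^2\big\rangle&\ge\log\sum_J\operatorname{per}(V_{J,J})\,r^{2(n-|J|)}-o(n)\\&=\log\operatorname{per}(V+r^2\,\mathrm{Id})-o(n).\end{aligned}\tag{5.4}$$

**The permanent.** Take the circulation $P$ given by (R) and delete its diagonal, losing mass at most $n/d$. Its row sums $p_i\in[0,1]$ have average $1-o(1)$.

Put $\theta=1-r^2$. The matrix $Q=\theta P+\operatorname{diag}(1-\theta p_i)$ is doubly stochastic. Apply (T4), using $P\le S$ and $(1-x)\log(1-x)\ge-x$ off the diagonal:
$$\log\operatorname{per}(V+r^2\,\mathrm{Id})\ge\sum_i\Big[\theta p_i\log(vp_i)-\theta p_i+(1-\theta p_i)\log\frac{r^2}{1-\theta p_i}\Big].$$
The summand is continuous in $(p_i,v)\in[0,1]\times[\frac12,2]$, and equals $-\theta=2U(r)$ at $(1,1)$. So the sum is $2nU(r)+o(n)$. Combine this with (5.3) and (5.4). ∎

Propositions 6 and 7 give (2.1). By Lemma 3, the circular law holds under (R).

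**Verification of (R).** In case 2, discard every cycle that meets $B$. The lost mass is at most $o(1/\delta)\,s(B)=o(n)$. Case 1 is the special case of cycles of length at most two.

In cases 3 and 4, let $P\le S$ be a circulation of maximum mass that vanishes on $B$. Then $S-P$ is a circulation whose support outside $B$ has no directed cycle. Order the vertices so that all its edges outside $B$ point forward. Across any initial segment, the backward mass of $S-P$ is at most $\delta n$, and the forward mass equals the backward mass.

Split the order into intervals of length $m$, the last possibly shorter. The mass of $S-P$ between different intervals is at most $2\delta n^2/m$. The mass inside the intervals is at most
$$\min\big\{m+n\|S-n^{-1}\mathbf 1\mathbf 1^{\mathsf T}\|,\ nm/d\big\}.$$
Take $m=\lceil n\sqrt\delta\,\rceil$ in case 3. In case 4 we have $\delta n=o(d)$, and we take $m=\lceil\sqrt{\delta nd}\,\rceil$. In both cases $S-P$ has mass $o(n)$. This completes the proof of Theorem B. ∎

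## 6. Proof of Theorem A

Put $S=A/d$. If $d>\sqrt n$, apply case 3 of Theorem B conditionally on $A$, using (T5). By splitting the sequence, we may therefore assume $d\le\sqrt n$.

Fix $z\ne0$ and let $M=X-z$. We will show that w.h.p. $u_n(z)\ge U(z)-o(1)$. Lemma 3 with $k=1$ then finishes the proof.

### Approximate null vectors are spread out

Let $x_k^*$ be the $k$th largest modulus of a coordinate of $x$. Put $k_1=\lfloor nd^{-21/20}\rfloor$.

**Lemma 8.** *There is $c_1>0$ such that w.h.p. the following holds for all $1\le k\le k_1$ and all $x\in\mathbb C^n$. With $p=k/n$ and $\ell=\lceil c_1dk/\log(1/p)\rceil$,*
$$\|Mx\|\le p^6\sqrt n\,x_k^*\quad\Longrightarrow\quad x^*_{k+\ell}\ge p^6x_k^*.$$

*Proof.* For a set $F$ of at most $dn/4$ positions,
$$\mathbb P(A=1\text{ on }F)\le(2d/n)^{|F|}. \tag{6.1}$$
To see this, condition on the presence of the earlier edges of $F$. A further edge $(i,j)$ can be removed by a switching $(i,j),(i',j')\mapsto(i,j'),(i',j)$ in at least $dn-|F|-2d^2\ge dn/2$ ways. Each outcome arises in at most $d^2$ ways.

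**Private rows.** Let $\Sigma$ be a set of $k$ columns. Call a row $i\notin\Sigma$ *private* if $A_{ij}=1$ for exactly one $j\in\Sigma$. By (6.1), the probability that some such $\Sigma$ has all its ones in at most $4dk/5$ rows is at most
$$\binom nk\binom n{\lfloor4dk/5\rfloor}\binom{dk}d^k\Big(\frac{2d}n\Big)^{dk}\le(e/p)^k\big(C(dp)^{1/5}\big)^{dk}.$$
Since $dp\le p^{1/21}$, the sum over $k$ is $o(1)$. So w.h.p. every $\Sigma$ has at least $3dk/5-k\ge dk/2$ private rows.

**Closed pairs.** Call a pair $\Sigma\subset\Sigma'$ of sizes $k$ and $k+\ell-1$ *closed* if at least $(1-p)k$ of the rows in $\Sigma$ have a one in a column of $\Sigma'$. Since $|\Sigma'|\le dk$, (6.1) bounds the expected number of closed pairs by
$$\binom nk\binom n{\ell-1}2^k(2d^2)^kp^{(1-p)k}\le\exp(Ck\log d+3c_1dk).$$
Here we used $p^{-p}\le e$.

For each pair, consider the vectors $u$ supported on $\Sigma'$ whose coordinates lie in $d^{-3}\mathbb Z[\mathrm i]$ and have modulus at most $1$. Since $\log d\le\log(1/p)$, there are at most $\exp(Ck\log d+Cc_1dk)$ of them.

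Call a private row $i$, with its unique $j\in\Sigma$, *useful for $u$* if
$$\sum_hA_{ih}|\xi_{ih}|\le d^2,\qquad\Big|\xi_{ij}+u_j\Big(\sum_{h\ne j}A_{ih}\xi_{ih}u_h-z\sqrt d\,u_i\Big)\Big|\ge\frac12. \tag{6.2}$$
Given $A$, these events are independent over the private rows, and each has probability at least $p_0/2-1/d$. If there are at least $dk/2$ private rows, Chernoff's bound gives at least $cdk$ useful rows, except with probability $e^{-cdk}$.

Choose $c_1$ small and take a union bound. W.h.p. there are at least $cdk$ useful rows for every $k$, every closed pair and every $u$. Also, w.h.p. $\|X\|_{\rm HS}^2\le dn$.

**Conclusion.** On these events, suppose that $x_k^*=1$, $\|Mx\|\le p^6\sqrt n$ and $x^*_{k+\ell}<p^6$. Let $\Sigma\subset\Sigma'$ index the largest $k$ and the largest $k+\ell-1$ coordinates.

At most $p^9k$ rows have $|(Mx)_i|>p$. At most $d^2np^8\le p^5k$ rows have $\|X_i\|_1>p^{-4}$. Every other row $i\in\Sigma$ has a one in a column of $\Sigma'$, because otherwise $|z|\le p+p^2$, which fails for large $d$. So the pair is closed.

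Form the vector with coordinates $1/x_j$ on $\Sigma$ and $x_h$ elsewhere. Round real and imaginary parts toward zero to multiples of $d^{-3}$. This gives one of the vectors $u$ above.

Before rounding, the second expression in (6.2) equals $\sqrt d\,|(Mx)_i/x_j|$. On a useful row, rounding changes it by $O(1/d)$. Thus at least $cdk$ rows have $|(Mx)_i|\ge1/(4\sqrt d)>p$, a contradiction. ∎

Now use the scaling $a_i=e^{-T}$, $b_j=1$, with its marginals $f_i,g_j$. Then
$$\Phi(T):=\Phi_\omega(M)=\tfrac12\log\det(M^*M+e^{-2T}),\qquad N(T):=-\Phi'(T)=\sum_if_i=\sum_jg_j.$$
Differentiating (3.2) in $b_j$ shows that the $g_j$ are the diagonal entries of
$$H=(1+e^{2T}M^*M)^{-1}.$$
Put $T_0=d^{1/4}$.

**Lemma 9.** *W.h.p., for every $T\ge T_0$ with $N(T)\ge n/T^2$, both of the sets*
$$\mathcal I=\{i:f_i\ge e^{-T/2}\},\qquad\mathcal J=\{j:g_j\ge e^{-T/2}\}$$
*have at least $nd^{-1/10}/4$ elements.*

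*Proof.* Since $M^{\mathsf T}$ has the same law as $M$, it suffices to treat $\mathcal J$. Fix $M$ satisfying Lemma 8, and let $x$ be a circular complex Gaussian vector with covariance $H$.

We have $\mathbb E\|Mx\|^2\le ne^{-2T}$. At least $n/(2T^2)$ indices have $g_j\ge1/(2T^2)$, and each of them has $\mathbb P(|x_j|<1/(10T))\le1/50$. Put $k_0=\min\{k_1,\lceil n/(4T^2)\rceil\}\ge nT^{-5}$. With probability at least $1/2$,
$$\|Mx\|\le2e^{-T}\sqrt n,\qquad x^*_{k_0}\ge\frac1{10T}.$$

Apply Lemma 8 repeatedly, replacing $k$ by $\min(k+\ell,k_1)$, and then once more at $k_1$. This takes $O(\log^2T)$ steps, each losing a factor of at most $T^{30}$. The lower bound on $x_k^*$ thus stays above $e^{-C\log^3T}$, so the hypothesis of Lemma 8 holds at every step.

The last step reaches at least $cnd^{-1/20}/\log d\ge nd^{-1/10}$ coordinates, all of modulus at least $e^{-T/8}$. A coordinate outside $\mathcal J$ is that large with probability at most $e^{-T/4}$. Taking expectations gives $nd^{-1/10}/2\le|\mathcal J|+ne^{-T/4}$, which proves the lemma. ∎

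### From $T_0$ to the determinant

We claim that w.h.p.
$$\log|\det M|\ge\Phi(T_0)-n/T_0. \tag{6.3}$$
Let $F=(\det M_{I^c,J^c})_{|I|=|J|}$ be the vector of all minors, with the norm
$$\|F\|_*=\sup_{T\ge T_0}e^{-n/T}\Big(\sum_{I,J}e^{-2T|I|}|F_{I,J}|^2\Big)^{1/2}.$$
By (3.2), $\log\|F\|_*=\sup_{T\ge T_0}(\Phi(T)-n/T)$.

The vector $F$ is nonzero and is affine in each row of $M$. Its derivative $\partial_{ij}F$ with respect to $M_{ij}$ does not depend on row $i$. Call row $i$ *pivotal* if
$$\sigma_{ij}\|\partial_{ij}F\|_*\ge3\|F\|_*$$
for at least $\sqrt d$ indices $j$. Condition on $A$ and the other rows, and apply Lemma 1 with $\beta$ equal to the $\lceil\sqrt d\,\rceil$th largest of the left sides. Each row is pivotal with probability at most $Cd^{-1/4}$. So w.h.p. at most $nd^{-1/5}$ rows are pivotal.

Suppose (6.3) fails. Then the supremum of $\Phi(T)-n/T$ is attained at a finite $T\ge T_0$. The right derivative there is nonpositive, so $N(T)\ge n/T^2$ and Lemma 9 applies.

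Up to sign, $\partial_{ij}F$ consists of the minors $F_{I,J}$ with $i\in I$ and $j\in J$, placed at $(I\setminus\{i\},J\setminus\{j\})$. By (3.3),
$$\|\partial_{ij}F\|_*^2\ge e^{2T}f_ig_j\|F\|_*^2\ge e^T\|F\|_*^2\qquad(i\in\mathcal I,\ j\in\mathcal J).$$
Since $e^T\ge9d$, every $i\in\mathcal I$ with at least $\sqrt d$ out-neighbors in $\mathcal J$ is pivotal.

By (T5), $\|S\mathbf 1_{\mathcal J}-(|\mathcal J|/n)\mathbf 1\|^2\le C|\mathcal J|/d$. So at most $Cn^2/(d|\mathcal J|)\le Cnd^{-9/10}$ rows have fewer than $\sqrt d$ such neighbors. This leaves at least $nd^{-1/10}/5$ pivotal rows, a contradiction. Hence (6.3) holds w.h.p.

### From a fixed $T$ to $T_0$

Apply Lemma 4, conditionally on $A$, to the scalings with $T=0,1,\dots,n$. By (T5) and the bounds $\|f\|^2,\|g\|^2\le N(T)$, w.h.p.
$$\frac{N(T)^2}n-\frac{CN(T)}{\sqrt d}\le\sum_{i,j}s_{ij}f_ig_j\le Cn\max(e^{-2T},1/d).$$
Since $N$ is decreasing, $N(T)\le Cn(e^{-T}+d^{-1/2})$ for all real $T\in[0,T_0]$.

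Integrate from a fixed $T_1$ to $T_0$, and use (6.3) and Lemma 2. W.h.p.,
$$u_n(z)\ge\frac{\Phi(T_1)}n-Ce^{-T_1}-Cd^{-1/4}\ge U(z)-Ce^{-T_1}-o(1).$$
Since $T_1$ is arbitrary, Theorem A follows. ∎
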